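\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage[margin=2.0cm]{geometry}
\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Dy}{\mathbb D}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title[Endpoint estimates for hypersurfaces of higher degree]
{On sharp endpoint estimates for discrete averages over hypersurfaces of higher degree}
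\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be an integral form of degree $k\ge3$ in $d$ variables with Birch
rank $D$, and let $A_\star$ be the maximal operator formed from the averages
over the integer points of the hypersurfaces $F=\lambda$. For $D>k2^k$, we
prove that
\[
 \#\{x:A_\star f(x)>t\}\le Ct^{-p_0}\sum_x|f(x)|^{p_0},
 \qquad p_0=\frac{D}{D-k}.
\]
It follows that the Birch--Magyar maximal operator of a nonsingular form in
$d>k2^k$ variables is bounded on $\ell^p(\Z^d)$ if and only if $p>d/(d-k)$.
This proves a conjecture of Cook and Hughes for nonsingular forms. For
singular forms, the conjecture holds with $D$ in place of $d$, and may fail
without this change. For the $k$-spheres $|x_1|^k+\dots+|x_d|^k=\lambda$, we
obtain the sharp range and the weak type endpoint when
$d>\min\{3\cdot2^{k-1},4(k-1)^2\}$.
\end{abstract}
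\maketitle

\section{Introduction and main results}
Let $k\ge3$, and let $F\in\Z[x_1,\dots,x_d]$ be a form of degree $k$. Fix a
bounded, compactly supported function $\phi\ge0$ on $\R^d$. For
$\lambda\in\N$, put
\[
 A_\lambda f(x):=\lambda^{1-d/k}
 \sum_{\substack{n\in\Z^d\\F(n)=\lambda}}\phi(\lambda^{-1/k}n)f(x-n)
 \quad\text{and}\quad
 A_\star f:=\sup_{\lambda\in\N}|A_\lambda f|.
\]
The \emph{Birch rank} of $F$ is
\[
 D:=d-\dim\{z\in\mathbb C^d:\nabla F(z)=0\},
\]
and $F$ is \emph{nonsingular} when $D=d$.

Write $s_\lambda=\sum_{F(n)=\lambda}\phi(\lambda^{-1/k}n)$. We call an
infinite arithmetic progression $\Lambda\subset\N$ \emph{regular} if
$s_\lambda\gtrsim\lambda^{d/k-1}$ for $\lambda\in\Lambda$. Regular
progressions exist if $D>(k-1)2^k$ and $\phi$ is smooth and positive at a
real point of $F=1$; see \cite{Birch,Magyar02,CH}. For regular $\Lambda$, the
\emph{Birch--Magyar maximal operator} is
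\[
 M_\Lambda f:=\sup_{\lambda\in\Lambda}
 \frac{\lambda^{d/k-1}}{s_\lambda}|A_\lambda f|.
\]
Since $M_\Lambda f\lesssim A_\star f$, we prove upper bounds for $A_\star$
and lower bounds for $M_\Lambda$. We consider general forms first, and then
diagonal forms, for which far fewer variables suffice.

\subsection{Forms of large Birch rank}
For the sum of $d\ge5$ squares, Magyar, Stein and Wainger \cite{MSW} showed
that the maximal operator is bounded on $\ell^p$ exactly when $p>d/(d-2)$.
Ionescu \cite{Ionescu} added a restricted weak type estimate at the endpoint.
In higher degree, Magyar \cite{Magyar02} obtained $\ell^2$ bounds for
$M_\Lambda$ under Birch's condition $D>(k-1)2^k$. Hughes
\cite[Appendix~A]{Hughes20} extended them to some exponents $p<2$, all of
which satisfy $p'<D/((k-1)2^{k-1})$. Here $p'=p/(p-1)$.

A point mass shows that $p'<d/k$, that is $p>d/(d-k)$, is necessary. Cook and
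Hughes \cite[Conjecture~1]{CH} conjectured that this condition is also
sufficient once $d$ is large in terms of $k$; see also \cite[Section~1]{BCSS}.
To our knowledge, this range has not previously been reached for any form of
degree $k\ge3$.

\subsubsection{The endpoint estimate}
The main result of this paper is a weak type bound at the critical exponent.

\begin{theorem}\label{thm:main}
Let $k\ge3$ and $D>k2^k$, and put $p_0=D/(D-k)$. Then
\begin{equation}\label{eq:weak}
 \#\{x\in\Z^d:A_\star f(x)>t\}\le Ct^{-p_0}\|f\|_{p_0}^{p_0}
\end{equation}
for all $t>0$ and $f\in\ell^{p_0}(\Z^d)$, where $C$ depends only on $F$ and
$\phi$. Moreover, $A_\star$ is bounded on $\ell^p(\Z^d)$ for
$p_0<p\le\infty$.
\end{theorem}

\subsubsection{Sharpness of the exponent}
The next statement is the familiar point mass obstruction when $m=d$, and a
simple variant of it when $m<d$.

\begin{proposition}\label{prop:necessary}
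Let $k<m\le d$, suppose that $F$ depends only on $x_1,\dots,x_m$, and let
$\Lambda$ be regular. Then $M_\Lambda$ is unbounded on $\ell^p(\Z^d)$ for
$1\le p\le m/(m-k)$.
\end{proposition}

Taking $m=d$ and applying Theorem~\ref{thm:main}, we obtain the conjectured
range.

\begin{corollary}\label{cor:nonsingular}
Let $F$ be a nonsingular form of degree $k\ge3$ in $d>k2^k$ variables, and
let $\Lambda$ be regular. Then $M_\Lambda$ is bounded on $\ell^p(\Z^d)$ if and
only if $p>d/(d-k)$. At $p=d/(d-k)$ it is of weak type $(p,p)$.
\end{corollary}

\begin{remark}
The formulation in \cite{CH} also admits singular forms. Take a nonsingular
form in $D>k2^k$ variables and regard it as a form in $d>D$ variables. Its
Birch rank is still $D$, and the two results above show that $M_\Lambda$ is
bounded exactly for $p>D/(D-k)$, however large $d$ is. Thus the conjecture
needs to be modified for singular forms, and $p_0$ is the best exponent that
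can be given in terms of $d$, $D$ and $k$.
\end{remark}

\subsubsection{Outline of the proof}
We adapt the endpoint scheme which Lee, Li, Liang and Shen
\cite[Sections~3, 4 and~6]{LLLS} use for spheres with sparse sets of radii.
In that scheme the small radii are summed in $\ell^1$. On the major arcs, the
operator is factored into an arithmetic part, which does not depend on the
radius, and an analytic part, which is estimated on each coset of a
sublattice. The remainder decays in $\ell^2$, and the boundary between small
and large radii is chosen according to the amplitude of $f$. The factorization
goes back to \cite{MSW}. Related balancing arguments were used earlier in
\cite{Bourgain85,Ionescu,Hughes17b}.

In higher degree, the known $\ell^2$ estimates for the remainder are too weak.
By a \emph{weight} we mean a function $w(x)=\omega(x_1)\cdots\omega(x_d)$ with
$0\le\omega\in C_c^\infty(\R)$. For real $R\ge1$ and $\alpha\in\T=\R/\Z$,
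define
\[
 T_{R,\alpha}f(x)=T^w_{R,\alpha}f(x)
 :=R^{-d}\sum_{n\in\Z^d}w(n/R)e^{2\pi i\alpha F(n)}f(x-n).
\]
The levels $\lambda\simeq R^k$ are controlled by
$R^k\int_\T|T_{R,\alpha}f|\,d\alpha$. An $\ell^2$ bound $R^{-\sigma d}$ for
$T_{R,\alpha}$ on the minor arcs, interpolated with the trivial $\ell^1$
bound, leads to the range $p'<2\sigma d/k$. To reach $p'<d/k$ in this way one
would need square-root cancellation in Weyl sums of degree $k$. We avoid this
by estimating $T_{R,\alpha}$ directly on $\ell^p$. Let $\|\cdot\|$ be the
distance to the nearest integer, and define the \emph{height}
\[
 Q_R(\alpha):=\min_{q\in\N}\max\{q,R^k\|q\alpha\|\}.
\]

\begin{theorem}\label{thm:weyl}
Let $k\ge3$ and $2^k\le p'<\infty$, and put
$\gamma(p)=p'/(p'+(k-2)2^{k-1})$. Then, for all $R\ge1$ and $\alpha\in\T$,
\begin{equation}\label{eq:weyl}
 \|T^w_{R,\alpha}\|_{\ell^p\to\ell^p}
 \le C_{F,w,p}\min\{R,Q_R(\alpha)^{\gamma(p)}\}^{-D/p'}.
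\end{equation}
\end{theorem}

If $D=d$ and $p'>2^k$, the right side is $O(R^{-d/p'})$ for all $\alpha$
outside a set of measure $o(1)$. This is the bound that square-root
cancellation would give, and a point mass shows that it is optimal. The proof
starts from a $T^*T$ argument, as in the restriction theorem of Tomas and Stein
\cite{Tomas} and the large value method of Hal\'asz and Montgomery
\cite{Montgomery}. It then uses the differencing method of Birch
\cite{Birch}, together with a stratification by rank of the kind used by
Davenport for cubic forms \cite{Davenport}.

\subsection{Diagonal forms and \texorpdfstring{$k$}{k}-spheres}
The most studied example is the $k$-spherical maximal operator
\[
 S_\star f(x):=\sup_{\lambda\in\N}\lambda^{1-d/k}
 \Big|\sum_{|n_1|^k+\dots+|n_d|^k=\lambda}f(x-n)\Big|;
\]
see \cite{Magyar97,Hughes17a,Hughes17b}. Its critical exponent is again
conjectured to be $d/(d-k)$ \cite{CH,Anderson}. The best earlier bounds that
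we know are those of Anderson, Cook, Hughes and Kumchev
\cite[Theorem~1]{ACHK}. For $d>k^2+k$, their range is
\[
 p'<2+\frac2k\bigl(1+(d-k^2-k)\tau_k\bigr),
 \qquad \tau_k=\max\Big\{2^{1-k},\frac1{k^2-k}\Big\}.
\]
As $d\to\infty$, this covers the fraction $2\tau_k\le1/2$ of the conjectured
range of $p'$. Put
\[
 d_k:=\min\{3\cdot2^{k-1},\,4(k-1)^2\}.
\]

\begin{theorem}\label{thm:diagonal}
Let $k\ge3$ and $d>d_k$. The conclusions of Theorem~\ref{thm:main} hold, with
$D=d$, for $F=c_1x_1^k+\dots+c_dx_d^k$, where the $c_i$ are nonzero integers.
The operator $S_\star$ is bounded on $\ell^p(\Z^d)$ if and only if
$p>d/(d-k)$, and is of weak type $(p,p)$ at $p=d/(d-k)$.
\end{theorem}

For example, for $d\ge13$ cubes the range $p'<(d+4)/6$ of \cite{ACHK} is
replaced by the sharp range $p'<d/3$. We do not expect the thresholds $k2^k$
and $d_k$ to be optimal. Below them, we do not improve on
\cite{Magyar02,Hughes20,ACHK}.

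\subsection{Organization}
Section~\ref{sec:prelim} contains the reduction to $T_{R,\alpha}$, the
properties of the height, and the $T^*T$ estimate.
Theorem~\ref{thm:weyl} is proved in Section~\ref{sec:weyl}.
Section~\ref{sec:decomp} derives an endpoint decomposition from three
single-scale estimates. Section~\ref{sec:endpoint} contains the proofs of
Theorem~\ref{thm:main} and Proposition~\ref{prop:necessary}. In
Section~\ref{sec:diagonal}, we check the three estimates for diagonal forms
and deduce Theorem~\ref{thm:diagonal}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We write $e(t)=e^{2\pi it}$, $e_q(t)=e(t/q)$ and
$\jp\tau=\max\{1,|\tau|\}$. For a vector $x$, $|x|$ is the maximum norm and
$\|x\|$ is the distance to the integer lattice in that norm. The symbols
$\|f\|_p$ and $\|T\|_{p\to p}$ refer to $\ell^p(\Z^d)$. We put
$\Dy=\{4,8,16,\dots\}$, and $\Z_q^\times$ is the set of reduced residues
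modulo $q$.

Implicit constants are allowed to depend on $F$, $\phi$, the weights, the
Lebesgue exponents and an arbitrarily small $\eps>0$. They never depend on
$R$, $\alpha$, $a$, $q$, $\tau$, $h$ or $f$. In an exponent $C\eps$, the
constant $C$ does not depend on $\eps$.

\subsection{The circle method}
Fix a weight $w$ which is at least one on a cube centered at the origin and
containing the support of $\phi$. Given $\lambda\in\N$, let $R$ be the least
element of $\Dy$ with $R^k\ge\lambda$. Then $R\le4\lambda^{1/k}$ and
$\phi(\lambda^{-1/k}n)\lesssim w(n/R)$. For $f\ge0$, orthogonality gives
\[
 A_\lambda f(x)\lesssim R^{k-d}\sum_{F(n)=\lambda}w(n/R)f(x-n)
 =R^k\int_\T e(-\lambda\alpha)T_{R,\alpha}f(x)\,d\alpha.
\]
As in \cite{Magyar97,MSW}, we discard the phase $e(-\lambda\alpha)$ and obtain
\begin{equation}\label{eq:majorant}
 A_\star f\lesssim\sup_{R\in\Dy}R^k\int_\T|T_{R,\alpha}f|\,d\alpha,
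 \qquad f\ge0.
\end{equation}
The major and minor arcs are
\[
 \mathfrak M_R=\{\alpha\in\T:Q_R(\alpha)\le R^{1/4}\}
 \quad\text{and}\quad \mathfrak m_R=\T\setminus\mathfrak M_R.
\]

\begin{lemma}\label{lem:height}
Let $R\ge1$. For each $b>2$,
\begin{equation}\label{eq:height-integral}
 \int_{\mathfrak m_R}Q_R(\alpha)^{-b}\,d\alpha\lesssim_b R^{-k-(b-2)/4}.
\end{equation}
For all $\alpha\in\T$ and $Y>0$,
\begin{equation}\label{eq:height-count}
 \#\{l\in\Z:0<|l|\le Y,\ R^k\|l\alpha\|\le Y\}
 \lesssim\frac{Y}{Q_R(\alpha)}+\frac{Y^2}{R^k}.
\end{equation}
\end{lemma}
\begin{proof}
For each $q$, the set where $R^k\|q\alpha\|\le Y$ has measure at most
$2YR^{-k}$. Hence $\{Q_R\le Y\}$ has measure at most $2Y^2R^{-k}$. A dyadic
summation gives \eqref{eq:height-integral}.

The planar lattice $\{(l,R^k(l\alpha-m)):l,m\in\Z\}$ has covolume $R^k$. Its
nonzero points have norm at least $Q_R(\alpha)$. This is the definition of the
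height if $l\ne0$, and follows from $Q_R(\alpha)\le R^k$ if $l=0$. Let $N$ be
the number of lattice points in $[-Y,Y]^2$. The left side of
\eqref{eq:height-count} is at most $N-1$. If these points are collinear, then
$N-1\le2Y/Q_R(\alpha)$. Otherwise $N\ge3$, and their convex hull splits into
at least $N-2$ lattice triangles, each of area at least $R^k/2$. In that case
$N\le3(N-2)\le24Y^2R^{-k}$.
\end{proof}

\subsection{A \texorpdfstring{$T^*T$}{T*T} estimate}
For $h\in\Z^d$, define
\[
 \kappa(h)=R^{-d}\sum_{n\in\Z^d}w\Big(\frac nR\Big)w\Big(\frac{n+h}R\Big)
 e\bigl(\alpha(F(n+h)-F(n))\bigr).
\]
Thus $|\kappa|\lesssim1$, and $\kappa$ is supported where $|h|\lesssim R$.

\begin{lemma}\label{lem:TT}
For $1<p\le2$,
\[
 \|T_{R,\alpha}\|_{p\to p}^{p'}\lesssim R^{-d}\sum_{h\in\Z^d}|\kappa(h)|^{p'/2}.
\]
\end{lemma}
\begin{proof}
Write $T=T_{R,\alpha}$. The kernel of $T^*T$ is $R^{-d}\kappa$. Since
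$1+1/p'=2/p'+1/p$, the inequalities of H\"older and Young give
\[
 \|Tf\|_2^2\le R^{-d}\|\kappa*f\|_{p'}\|f\|_p
 \le R^{-d}\|\kappa\|_{p'/2}\|f\|_p^2.
\]
Let $I$ run through a grid of cubes of side $R$. Each $T(f\one_I)$ is
supported in a fixed dilate of $I$, so
\[
 \|T(f\one_I)\|_p\lesssim R^{d/p-d/2}\|T(f\one_I)\|_2
 \le R^{-d/p'}\|\kappa\|_{p'/2}^{1/2}\|f\one_I\|_p.
\]
The dilated cubes have bounded overlap. Summing the $p$-th powers over $I$
proves the lemma.
\end{proof}

\section{A Weyl inequality in \texorpdfstring{$\ell^p$}{lp}}\label{sec:weyl}
Let $\Gamma$ be the symmetric $k$-linear form whose coefficients are the
integers $\partial_{i_1}\cdots\partial_{i_k}F$. For a tuple of vectors
$\bx=(x_1,\dots,x_{k-2})$, let $B(\bx)$ be the $d\times d$ matrix defined by
\[
 n\cdot B(\bx)h=\Gamma(x_1,\dots,x_{k-2},h,n).
\]
Then $B(z,\dots,z)z=(k-1)!\,\nabla F(z)$. We bound $\kappa(h)$ by the number
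of $\bx$ for which $\alpha B(\bx)h$ is close to $\Z^d$. We then sum over $h$
with the rank of $B(\bx)$ fixed.

\subsection{Differencing and shrinking}
We use Davenport's shrinking lemma \cite[Lemma~12.6]{Davenport} in the
following form. If $S$ is a real symmetric $d\times d$ matrix, $P\ge2$,
$0<\delta\le1/P$ and $0<\eta\le1$, then
\begin{equation}\label{eq:shrink}
 \#\{x\in\Z^d:|x|<P,\ \|Sx\|<\delta\}
 \le C_d\,\eta^{-d}\,\#\{x\in\Z^d:|x|<\eta P,\ \|Sx\|<\eta\delta\}.
\end{equation}
In Davenport's notation, $a=(P/\delta)^{1/2}$, $Z_2=(P\delta)^{1/2}$ and
$Z_1=\eta Z_2$. The next lemma is the argument of \cite[Section~2]{Birch},
applied to a smoothly weighted sum with $h$ held fixed.

\begin{lemma}\label{lem:difference}
For $1\le X\le R$ and $h\in\Z^d$,
\[
 |\kappa(h)|^{2^{k-2}}\lesssim X^{-(k-2)d}\,
 \#\{\bx\in\Z^{(k-2)d}:|\bx|<X,\ \|\alpha B(\bx)h\|<X^{k-2}R^{1-k}\}.
\]
\end{lemma}
\begin{proof}
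Put $P=C_0R$, where $C_0\ge2$ exceeds the diameter of the support of $w$.
Differencing $F(n+h)-F(n)$ in the directions $x_1,\dots,x_{k-2}$ produces
$n\cdot B(\bx)h$ plus a term independent of $n$. Squaring $k-2$ times and
using the Cauchy--Schwarz inequality, we find that
\[
 |\kappa(h)|^{2^{k-2}}\lesssim P^{-(k-2)d}\sum_{|\bx|<P}
 \Big|R^{-d}\sum_nv_{h,\bx}(n/R)\,e(n\cdot\alpha B(\bx)h)\Big|.
\]
Here $v_{h,\bx}$ is a product of $2^{k-1}$ translates of $w$, one of which is
$w$ itself. Its support and derivatives are bounded uniformly. By repeated
summation by parts, the absolute value is
$O((1+P\|\alpha B(\bx)h\|)^{-d-1})$.

Fix $x_2,\dots,x_{k-2}$. Then $\alpha B(\bx)h=Sx_1$ for a real symmetric
matrix $S$. Divide $[-P,P)^d$ into $2^d$ half-open cubes of side $P$, and
$\T^d$ into half-open cells of side $1/\lceil P\rceil$. If $x_1$ and $x_1'$
lie in one cube and their images under $S$ lie in one cell, then
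$|x_1-x_1'|<P$ and $\|S(x_1-x_1')\|<1/P$. The suprema of
$(1+P\|\theta\|)^{-d-1}$ over the cells have a bounded sum. Therefore
\[
 \sum_{|x_1|<P}(1+P\|Sx_1\|)^{-d-1}
 \lesssim\#\{x_1:|x_1|<P,\ \|Sx_1\|<1/P\},
\]
and hence
\[
 |\kappa(h)|^{2^{k-2}}\lesssim P^{-(k-2)d}\,
 \#\{\bx:|\bx|<P,\ \|\alpha B(\bx)h\|<1/P\}.
\]
Take $\eta=X/P$. For $i=1,\dots,k-2$ in turn, apply \eqref{eq:shrink} to the
variable $x_i$ with $\delta=\eta^{i-1}/P$. The total cost is
$O(\eta^{-(k-2)d})$, and the final threshold is
$\eta^{k-2}/P\le X^{k-2}R^{1-k}$.
\end{proof}

\subsection{Matrices of small rank}
\begin{lemma}\label{lem:rank}
For $0\le r\le d$ and $X\ge1$,
\[
 X^{-(k-2)d}\,\#\{\bx\in\Z^{(k-2)d}:|\bx|<X,\ \rank B(\bx)\le r\}
 \lesssim X^{r-D}.
\]
\end{lemma}
\begin{proof}
We follow \cite[Section~3]{Birch}. The set
$Z=\{(\bx,h)\in\mathbb C^{(k-1)d}:B(\bx)h=0\}$ is a cone, so each of its
irreducible components contains the origin. The diagonal
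$x_1=\dots=x_{k-2}=h$ has codimension $(k-2)d$, and it meets $Z$ in a copy of
$\{\nabla F=0\}$. The affine dimension theorem gives
$\dim Z\le(k-2)d+d-D$.

Let $Y_r\subset\mathbb C^{(k-2)d}$ be the algebraic set where
$\rank B(\bx)\le r$. The fibers of $Z$ over $Y_r$ have dimension at least
$d-r$. Thus $\dim Y_r\le(k-2)d+r-D$. Finally, a fixed algebraic set of
dimension $m$ contains $O(X^m)$ integer points of norm less than $X$
\cite[Lemma~3.1]{Birch}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weyl}}
\begin{proof}
Write $Q=Q_R(\alpha)$ and $s=p'/2^{k-1}\ge2$, so that
$\gamma=\gamma(p)=s/(s+k-2)$. Set
\[
 H=\min\{R,Q^\gamma\}\quad\text{and}\quad X=H^{1/s}.
\]
Then $1\le X\le H\le R$, and
\begin{equation}\label{eq:parameters}
 HX^{k-2}=H^{1/\gamma}\le Q,\qquad HX^{2k-4}\le H^{k-1}\le R^{k-1}.
\end{equation}
For $0\le r\le d$, define
\[
 N_r(h)=X^{-(k-2)d}\,\#\{\bx:|\bx|<X,\ \rank B(\bx)=r,\
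 \|\alpha B(\bx)h\|<X^{k-2}R^{1-k}\}.
\]
Since $p'/2=2^{k-2}s$, Lemmas~\ref{lem:difference} and~\ref{lem:rank} give
\begin{equation}\label{eq:Nr-sup}
 |\kappa(h)|^{p'/2}\lesssim\sum_{r=0}^dN_r(h)^s
 \quad\text{and}\quad N_r(h)\lesssim X^{r-D}.
\end{equation}

Fix $\bx$ with $|\bx|<X$ and $\rank B(\bx)=r$. We count the $h$ with
$|h|\le C_0R$ for which $\bx$ contributes to $N_r(h)$. Each coordinate $l$ of
$B(\bx)h$ is an integer satisfying
\[
 |l|\le Y\quad\text{and}\quad R^k\|l\alpha\|\le Y,
 \qquad\text{where } Y=CRX^{k-2}.
\]
By \eqref{eq:height-count} and \eqref{eq:parameters}, the number of such
integers, including zero, is
\[
 \lesssim1+\frac{RX^{k-2}}Q+\frac{X^{2k-4}}{R^{k-2}}\lesssim\frac RH.
\]
Choose an invertible $r\times r$ submatrix of $B(\bx)$. The vector $h$ is
determined by its $d-r$ coordinates outside the chosen columns, together with
the $r$ coordinates of $B(\bx)h$ in the chosen rows. So there are
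$O(R^{d-r}(R/H)^r)$ possibilities for $h$. Summing over $\bx$ by
Lemma~\ref{lem:rank}, we obtain
\[
 R^{-d}\sum_{|h|\le C_0R}N_r(h)\lesssim X^{r-D}H^{-r}.
\]
Combining this with the second bound in \eqref{eq:Nr-sup} and with $X^s=H$
yields
\[
 R^{-d}\sum_{|h|\le C_0R}N_r(h)^s\lesssim X^{s(r-D)}H^{-r}=H^{-D}
\]
for every $r$. Since $\kappa(h)=0$ for $|h|>C_0R$, the first bound in
\eqref{eq:Nr-sup} and Lemma~\ref{lem:TT} prove \eqref{eq:weyl}.
\end{proof}

\section{An endpoint decomposition}\label{sec:decomp}
\subsection{Three single-scale estimates}
Assume that $D>2k$. Define $p_0$ and $p_-$ by
\[
 p_0'=\frac Dk\quad\text{and}\quad p_-'=\frac{4D}{3k},
\]
so that $1<p_-<p_0<2$. We call $F$ \emph{admissible} if there are $b>2$ and
$p_+\in(p_0,2)$ such that, for every weight,
\begin{align}
 \|T_{q,a/q}\|_{p_0\to p_0}&\lesssim q^{-b}
   &&(q\in\N,\ a\in\Z_q^\times),\label{eq:A}\\
 \|T_{R,\tau/R^k}\|_{p_-\to p_-}&\lesssim\jp\tau^{-3/2}
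   &&(\tau\in\R,\ R\ge2\jp\tau),\label{eq:B}\\
 \int_{\mathfrak m_R}\|T_{R,\alpha}\|_{p_+\to p_+}\,d\alpha
   &\lesssim R^{-D/p_+'}&&(R\in\Dy).\label{eq:C}
\end{align}
These estimates will control the arithmetic factor, the analytic factor and
the remainder, in that order.

\begin{proposition}\label{prop:admissible}
If $D>k2^k$, then $F$ is admissible.
\end{proposition}
\begin{proof}
Since $k\ge3$, the inequality $\gamma(p)>2/k$ is equivalent to $p'>2^k$. It
therefore holds for $p=p_0$ and $p=p_-$.

If $1\le r<q$ and $a\in\Z_q^\times$, then $q^k\|ra/q\|\ge q^{k-1}\ge q$. Thus
$Q_q(a/q)=q$, and Theorem~\ref{thm:weyl} gives \eqref{eq:A} with
$b=k\gamma(p_0)>2$.

Let $R\ge2\jp\tau$. If $1\le r<|\tau|$, then $r|\tau|R^{-k}\le1/4$, so
$R^k\|r\tau/R^k\|=r|\tau|\ge|\tau|$. Hence $Q_R(\tau/R^k)\ge\jp\tau$, and the
minimum in \eqref{eq:weyl} is at least $\jp\tau^{2/k}$. As $D/p_-'=3k/4$, this
proves \eqref{eq:B}.

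Finally, write $\nu=D/p'$. The three inequalities
\[
 p'>2^k,\qquad \gamma(p)\nu>2,\qquad \nu<k+\frac{\gamma(p)\nu-2}4
\]
hold at $p=p_0$, where $\nu=k$. By continuity they hold at some $p=p_+>p_0$.
For this exponent, Theorem~\ref{thm:weyl} and \eqref{eq:height-integral} bound
the left side of \eqref{eq:C} by a constant times
\[
 R^{-\nu}+\int_{\mathfrak m_R}Q_R(\alpha)^{-\gamma(p)\nu}\,d\alpha
 \lesssim R^{-\nu}.\qedhere
\]
\end{proof}

\subsection{The analytic factor}
By the homogeneity of $F$, the kernel of $T_{R,\tau/R^k}$ is the restriction
to $\Z^d$ of
\[
 K_{R,\tau}(x)=R^{-d}w(x/R)\,e(\tau F(x/R)).
\]
This function is supported where $|x|\lesssim R$, and
\begin{equation}\label{eq:K}
 |K_{R,\tau}|\lesssim R^{-d},\qquad
 |\nabla K_{R,\tau}|\lesssim\jp\tau R^{-d-1}.
\end{equation}
We pass from one scale to all dyadic scales by standard square function and
Calder\'on--Zygmund arguments; compare \cite{DR} and \cite[Section~3]{LLLS}.

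\begin{lemma}\label{lem:analytic}
Assume \eqref{eq:B}. Let $\rho>0$, $\tau\in\R$ and
$\mathcal R=\{2^j\rho:j\in\Z\}\cap[2\jp\tau,\infty)$. Then, uniformly in
$\rho$ and $\tau$,
\[
 \Big\|\sup_{R\in\mathcal R}|K_{R,\tau}*f|\Big\|_{p_0}
 \lesssim\jp\tau^{-5/4}\|f\|_{p_0}.
\]
\end{lemma}
\begin{proof}
Write $L=\jp\tau$, $\eta=L^{-5/4}$, $K_R=K_{R,\tau}$ and $p=p_-$, and denote
the supremum by $K_\star f$. We prove a strong type $(2,2)$ bound and a weak
type $(p,p)$ bound, both with constant $O(\eta)$. The lemma then follows by
Marcinkiewicz interpolation.

The supremum of a multiplier is at most its $\ell^p$ operator norm, so
\eqref{eq:B} gives $|\wh K_R|\lesssim L^{-3/2}$. Let $\chi_R$ be the uniform
probability measure on $\{n\in\Z^d:|n|\le R\}$, and put
$m_R=\wh K_R-\wh K_R(0)\wh\chi_R$. Then
\[
 |m_R(\xi)|\lesssim\min\Big\{R\|\xi\|,\ L^{-3/2},\ \frac L{R\|\xi\|}\Big\}.
\]
The first bound uses $m_R(0)=0$. The last follows from \eqref{eq:K} and one
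summation by parts. Consequently
$\sum_{R\in\mathcal R}|m_R|^2\lesssim L^{-3}\log(2L)\lesssim\eta^2$.
Plancherel's theorem and the Hardy--Littlewood maximal theorem give
$\|K_\star f\|_2\lesssim\eta\|f\|_2$.

By homogeneity, the weak type bound amounts to
$\#\{K_\star f>2\eta\}\lesssim\|f\|_p^p$. Let $I$ run through the maximal
dyadic cubes of $\Z^d$ on which the mean of $|f|^p$ exceeds one. Single points
count as dyadic cubes. Write $f=g+\sum_Ib_I$, where $b_I=(f-f_I)\one_I$ and
$f_I$ is the mean of $f$ on $I$. Then $|g|\lesssim1$, and
\[
 \|g\|_2^2+\sum_I\#I+\sum_I\|b_I\|_p^p\lesssim\|f\|_p^p.
\]
The $\ell^2$ estimate shows that $\#\{K_\star g>\eta\}\lesssim\|f\|_p^p$.

For $j\ge0$, let $b_{R,j}$ be the sum of those $b_I$ for which the side of $I$
lies in $(2^{-j-1}R,2^{-j}R]$. Let $\Omega$ be the union of large fixed
dilates of the cubes $I$, so that $\#\Omega\lesssim\|f\|_p^p$. If the side of
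$I$ exceeds $R$, then $K_R*b_I$ vanishes outside $\Omega$. Thus, outside
$\Omega$,
\[
 K_\star(f-g)\le\sum_{j\ge0}
 \Big(\sum_{R\in\mathcal R}|K_R*b_{R,j}|^p\Big)^{1/p}.
\]
Each $b_I$ has mean zero, so \eqref{eq:K} implies
$|K_R*b_{R,j}|\lesssim2^{-j}L\,\chi_{CR}*|b_{R,j}|$. Together with
\eqref{eq:B}, this gives
\[
 \|K_R*b_{R,j}\|_p\lesssim\min\{L^{-3/2},2^{-j}L\}\|b_{R,j}\|_p.
\]
For fixed $j$, each cube $I$ occurs for at most one $R\in\mathcal R$. Hence
\[
 \|K_\star(f-g)\|_{\ell^p(\Z^d\setminus\Omega)}
 \lesssim\sum_{j\ge0}\min\{L^{-3/2},2^{-j}L\}\|f\|_p\lesssim\eta\|f\|_p,
\]
and Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Factorization on the major arcs}
Fix a weight $\psi$ such that $\sum_{m\in\Z^d}\psi(x-m)=1$ for all $x\in\R^d$.
Define
\[
 U_{a/q}=T^\psi_{q,a/q}\quad\text{and}\quad
 V_{R,q,\tau}g(x)=\sum_{m\in\Z^d}K_{R/q,\tau}(m)g(x-qm).
\]
The operator $U_{a/q}$ does not depend on $R$.

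\begin{lemma}\label{lem:factor}
If $q\le R$ and $1\le p\le\infty$, then
\[
 \|T_{R,a/q+\tau/R^k}-V_{R,q,\tau}U_{a/q}\|_{p\to p}\lesssim q\jp\tau/R.
\]
\end{lemma}
\begin{proof}
We have $K_{R/q,\tau}(m)=q^dK_{R,\tau}(qm)$ and $F(n-qm)\equiv F(n)\pmod q$.
The kernel of the difference is therefore
\[
 e_q(aF(n))\sum_{m\in\Z^d}
 \bigl[K_{R,\tau}(n)-K_{R,\tau}(qm)\bigr]\psi(n/q-m).
\]
Only terms with $|n-qm|\lesssim q$ occur. By \eqref{eq:K}, the kernel is
$O(q\jp\tau R^{-d-1})$ and is supported where $|n|\lesssim R$. Its $\ell^1$
norm is thus $O(q\jp\tau/R)$.
\end{proof}

\subsection{The decomposition}
Define the sublinear operators
\[
 \mathcal Wf=\sup_{R\in\Dy}R^k\int_{\mathfrak M_R}|T_{R,\alpha}f|\,d\alpha
 \quad\text{and}\quad
 E_Rf=R^k\int_{\mathfrak m_R}|T_{R,\alpha}f|\,d\alpha.
\]

\begin{proposition}\label{prop:decomp}
Let $F$ be admissible. For finitely supported $f\ge0$,
\begin{equation}\label{eq:split}
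 A_\star f\lesssim\mathcal Wf+\sup_{R\in\Dy}E_Rf,
\end{equation}
and
\begin{align}
 \|\mathcal Wf\|_{p_0}&\lesssim\|f\|_{p_0},\label{eq:W}\\
 \|E_Rf\|_1&\lesssim R^k\|f\|_1,\label{eq:E1}\\
 \|E_Rf\|_{p_+}^{p_+}&\lesssim R^{-(D-k)(p_+-p_0)}\|f\|_{p_+}^{p_+}.
 \label{eq:Ep}
\end{align}
\end{proposition}
\begin{proof}
The bound \eqref{eq:split} follows from \eqref{eq:majorant}, and
\eqref{eq:E1} follows from $\|T_{R,\alpha}\|_{1\to1}\lesssim1$. Minkowski's
inequality and \eqref{eq:C} give \eqref{eq:Ep}, because
$(k-D/p_+')p_+=-(D-k)(p_+-p_0)$.

It remains to prove \eqref{eq:W}. Each $\alpha\in\mathfrak M_R$ can be written
as $a/q+\tau/R^k$ with $a\in\Z_q^\times$ and $q\jp\tau\le R^{1/4}$. Therefore
\[
 R^k\int_{\mathfrak M_R}|T_{R,\alpha}f|\,d\alpha
 \le\sum_{q\ge1}\sum_{a\in\Z_q^\times}\int_{q\jp\tau\le R^{1/4}}
 |T_{R,a/q+\tau/R^k}f|\,d\tau.
\]
For fixed $R$, the triples $(q,a,\tau)$ on the right have total measure at
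most $2R^{1/2}$. By Lemma~\ref{lem:factor}, replacing each operator by
$V_{R,q,\tau}U_{a/q}$ causes an error with $\ell^{p_0}$ norm
$O(R^{1/2}R^{-3/4}\|f\|_{p_0})$. These errors are summable over $R\in\Dy$.

On each coset of $q\Z^d$, identified with $\Z^d$, the operator $V_{R,q,\tau}$
is convolution with $K_{R/q,\tau}$. If $R\in\Dy$ and $q\jp\tau\le R^{1/4}$,
then $R/q\ge2\jp\tau$. Apply Lemma~\ref{lem:analytic} with $\rho=1/q$ on each
coset, sum the $p_0$-th powers, and use \eqref{eq:A}. The result is
\[
 \Big\|\sup_{R\in\Dy:\,q\jp\tau\le R^{1/4}}|V_{R,q,\tau}U_{a/q}f|\Big\|_{p_0}
 \lesssim\jp\tau^{-5/4}\|U_{a/q}f\|_{p_0}
 \lesssim\jp\tau^{-5/4}q^{-b}\|f\|_{p_0}.
\]
Since $\sum_qq^{1-b}$ and $\int_\R\jp\tau^{-5/4}\,d\tau$ are finite,
\eqref{eq:W} follows.
\end{proof}

\section{Sufficient and necessary conditions}\label{sec:endpoint}
\subsection{Summation according to amplitude}
Where $f$ has amplitude $u$, we use \eqref{eq:E1} for the scales
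$R<u^{1/(D-k)}$ and \eqref{eq:Ep} for the remaining scales.

\begin{proposition}\label{prop:endpoint}
If $F$ is admissible, then \eqref{eq:weak} holds, and $A_\star$ is bounded on
$\ell^p(\Z^d)$ for $p_0<p\le\infty$.
\end{proposition}
\begin{proof}
Since $A_\star f\le A_\star|f|$, monotone convergence allows us to assume that
$f$ is nonnegative and finitely supported. By \eqref{eq:split}, \eqref{eq:W}
and homogeneity, \eqref{eq:weak} will follow from
\begin{equation}\label{eq:E-weak}
 \#\Big\{x:\sup_{R\in\Dy}E_Rf(x)>2\Big\}\lesssim\|f\|_{p_0}^{p_0}.
\end{equation}
Put $f^R=f\one_{\{f>R^{D-k}\}}$ and $f_R=f-f^R$. If $E_Rf(x)>2$, then
$E_Rf^R(x)>1$ or $E_Rf_R(x)>1$. The left side of \eqref{eq:E-weak} is
therefore at most
\[
 \sum_{R\in\Dy}\|E_Rf^R\|_1+\sum_{R\in\Dy}\|E_Rf_R\|_{p_+}^{p_+}.
\]
By \eqref{eq:E1}, the first sum is
\[
 \lesssim\sum_xf(x)\sum_{R\in\Dy:\,R^{D-k}<f(x)}R^k
 \lesssim\sum_xf(x)^{1+k/(D-k)}=\|f\|_{p_0}^{p_0}.
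\]
By \eqref{eq:Ep}, the second is
\[
 \lesssim\sum_{x:f(x)>0}f(x)^{p_+}
 \sum_{R\in\Dy:\,R^{D-k}\ge f(x)}R^{-(D-k)(p_+-p_0)}
 \lesssim\|f\|_{p_0}^{p_0}.
\]
This proves \eqref{eq:weak}.

Let $m_\lambda=\lambda^{1-d/k}s_\lambda$ be the mass of the kernel of
$A_\lambda$. If $I$ is a sufficiently large cube, then
$A_\lambda\one_I=m_\lambda$ on at least half of $I$. When $m_\lambda>0$,
\eqref{eq:weak} with $t=m_\lambda/2$ shows that $m_\lambda\lesssim1$,
uniformly in $\lambda$. Thus $A_\star$ is bounded on $\ell^\infty$, and
Marcinkiewicz interpolation gives the remaining exponents.
\end{proof}

\subsection{Proofs of the results for general forms}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Propositions~\ref{prop:admissible} and~\ref{prop:endpoint}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:necessary}]
Write $x=(y,z)\in\Z^m\times\Z^{d-m}$. For $\lambda\in\Lambda$, let
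$\pi_\lambda$ be the projection to $\Z^m$ of the probability kernel of
$m_\lambda^{-1}A_\lambda$. It is supported where $F(y)=\lambda$ and
$|y|\lesssim\lambda^{1/k}$. In particular, these supports are disjoint.

Let $f_M$ be the indicator of $\{(0,z):|z|\le M\}$, which is a point mass if
$m=d$. Then $m_\lambda^{-1}A_\lambda f_M(y,z)=\pi_\lambda(y)$ whenever
$|z|\le M-C\lambda^{1/k}$. Taking finitely many $\lambda$ and letting
$M\to\infty$, we see that
\[
 \sum_{\lambda\in\Lambda}\|\pi_\lambda\|_{\ell^p(\Z^m)}^p
 \le\|M_\Lambda\|_{p\to p}^p.
\]
For large $N$, the sum of the $\pi_\lambda$ with
$\lambda\in\Lambda\cap(N,2N]$ has mass $\gtrsim_\Lambda N$ and is supported on
$O(N^{m/k})$ points. H\"older's inequality gives
\[
 \sum_{\lambda\in\Lambda\cap(N,2N]}\|\pi_\lambda\|_{\ell^p(\Z^m)}^p
 \gtrsim_\Lambda N^{p-(p-1)m/k}.
\]
The exponent is nonnegative when $p\le m/(m-k)$, so the sum over dyadic $N$
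diverges.
\end{proof}

\section{Endpoint estimates for diagonal forms}\label{sec:diagonal}
Let $F=c_1x_1^k+\dots+c_dx_d^k$ be as in Theorem~\ref{thm:diagonal}, so that
$D=d$. Put
\[
 \ell=k-1,\qquad \mu=\min\{2^\ell,\ell(\ell+1)\},\qquad
 J=\min\{2^{\ell-1},\ell(\ell-1)\}.
\]
Then $\mu$ is even and $J\ge\ell\ge2$. Each of $3\cdot2^\ell$ and $4\ell^2$ is
at least $2(\mu+J)$ and at least $2\ell(\ell+1)$. Hence $d>d_k$ implies
\begin{equation}\label{eq:dimension}
 d>2(\mu+J)\quad\text{and}\quad d>2k\ell.
\end{equation}

For an integer $h\ne0$, let $G_h(x)=((x+h)^k-x^k)/h$. This is an integer
polynomial of degree $\ell$ with leading coefficient $k$. The function
$\kappa$ is a product of one-dimensional factors $\kappa_c$, where
$c\in\{c_1,\dots,c_d\}$. They satisfy $|\kappa_c|\lesssim1$, vanish unless
$|h|\lesssim R$, and are given for $h\ne0$ by
\[
 \kappa_c(h)=\frac1R\sum_{n\in\Z}\omega\Big(\frac nR\Big)
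 \omega\Big(\frac{n+h}R\Big)e(ch\alpha\,G_h(n)).
\]
With $\nu=d/p'$, Lemma~\ref{lem:TT} gives
\begin{equation}\label{eq:tensor}
 \|T_{R,\alpha}\|_{p\to p}\lesssim R^{-\nu}\max_c\Sigma_c(\alpha)^\nu,
 \qquad\text{where }\Sigma_c(\alpha)=\sum_{h\in\Z}|\kappa_c(h)|^{p'/2}.
\end{equation}

\subsection{Exponential sums in one variable}
We quote three results. The first is Hua's bound
\cite[Theorem~7.1]{Vaughan}. If $g\in\Z[x]$ has degree $j$, and no prime
divides both $r$ and all the nonconstant coefficients of $g$, then
\begin{equation}\label{eq:hua}
 \Big|\frac1r\sum_{y\bmod r}e_r(g(y))\Big|\lesssim_{j,\eps}r^{-1/j+\eps}.
\end{equation}
Next, let $g\in\R[x]$ have degree $\ell$, and suppose that its leading
coefficient is within $r^{-2}$ of a reduced fraction with denominator $r$.
The inequalities of Weyl and Vinogradov
\cite[Theorems~4 and~5]{Bourgain17} give
\begin{equation}\label{eq:weyl-vinogradov}
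 \Big|\sum_{1\le n\le N}e(g(n))\Big|
 \lesssim_{\ell,\eps}N^{1+\eps}(r^{-1}+N^{-1}+rN^{-\ell})^{1/J}.
\end{equation}
Finally, the Vinogradov mean value theorem \cite{BDG} implies that, for
$2s=\ell(\ell+1)$ and any integers $u_1,\dots,u_\ell$, the system
\begin{equation}\label{eq:vinogradov}
 \sum_{i=1}^s(x_i^j-y_i^j)=u_j\qquad(1\le j\le\ell)
\end{equation}
has $O(N^{\ell(\ell+1)/2+\eps})$ integer solutions with $|x_i|,|y_i|\le N$.

The next two lemmas are classical in substance. We give the proofs because
the estimates must be uniform in $h$.

\begin{lemma}\label{lem:poisson}
Let $2\le j\le k$ and $R\ge1$. Let $G\in\Z[x]$ have degree $j$, with the
coefficient of $x^i$ of size $O(R^{j-i})$ for $1\le i\le j$. Let
$v\in C_c^\infty(\R)$ have support in a fixed interval and $C^2$ norm $O(1)$.
Suppose that $\theta=a/r+\beta$, where $\gcd(a,r)=O(1)$ and
$r\jp{R^j\beta}=O(R)$. Then
\[
 \sup_{\xi\in\R}\Big|\frac1R\sum_{n\in\Z}v(n/R)e(\theta G(n)+\xi n)\Big|
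 \lesssim r^\eps\bigl(r\jp{R^j\beta}\bigr)^{-1/j}.
\]
\end{lemma}
\begin{proof}
By Poisson summation in each residue class modulo $r$, the normalized sum
equals
\[
 \sum_{m\in\Z}\Big(\frac1r\sum_{y\bmod r}e_r(aG(y)+my)\Big)
 \int_\R v(x)\,e\Big(\beta G(Rx)+\frac Rr(r\xi-m)x\Big)\,dx.
\]
The leading coefficient of $aG(y)+my$ has a bounded common factor with $r$.
After cancelling the factor common to $r$ and all the nonconstant
coefficients, \eqref{eq:hua} bounds each normalized complete sum by
$O(r^{-1/j+\eps})$.

The $j$-th derivative of the phase is a constant of size
$\gtrsim R^j|\beta|$. Van der Corput's lemma \cite[Chapter~VIII]{Stein} bounds
each integral by $O(\jp{R^j\beta}^{-1/j})$. We use this for the $O(1)$ values
of $m$ with $|r\xi-m|\le C$, where $C$ is a large constant. On the support of
$v$, the derivatives of positive order of $\beta G(Rx)$ are
$O(R^j|\beta|)=O(R/r)$. For the other values of $m$, two integrations by parts
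therefore bound the integral by a constant times
\[
 (R/r)^{-2}|r\xi-m|^{-2}\lesssim\jp{R^j\beta}^{-2}|r\xi-m|^{-2}.
\]
Summing over $m$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:kappa}
Let $R\in\Dy$ and $0<|h|\lesssim R$. Then
\begin{equation}\label{eq:mean}
 \int_\T|\kappa_c(h)|^\mu\,d\alpha\lesssim R^{-\ell+\eps}.
\end{equation}
Moreover, for each $\alpha$, either
\begin{equation}\label{eq:small}
 |\kappa_c(h)|\le C_\eps R^{-1/J+\eps},
\end{equation}
or there is $r\in\N$ such that
\begin{equation}\label{eq:large}
 L:=\max\{r,R^\ell\|rkch\alpha\|\}\le R
 \quad\text{and}\quad|\kappa_c(h)|\lesssim R^\eps L^{-1/\ell}.
\end{equation}
\end{lemma}
\begin{proof}
Let $S(\theta)=\sum_{|x|\le CR}e(\theta G_h(x))$. Since $\mu$ is even,
orthogonality bounds the integral in \eqref{eq:mean} by
$O(R^{-\mu}\int_\T|S|^\mu)$. The last integral counts the solutions of
\[
 \sum_{i=1}^{\mu/2}(G_h(x_i)-G_h(y_i))=0,\qquad|x_i|,|y_i|\le CR.
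\]
We show that there are $O(R^{\mu-\ell+\eps})$ of them.

Suppose that $\mu=\ell(\ell+1)$, and define $u_1,\dots,u_\ell$ by
\eqref{eq:vinogradov}. There are $O(R^{\ell(\ell-1)/2})$ choices for
$u_1,\dots,u_{\ell-1}$, and the equation then determines $u_\ell$. The number
of solutions is $O(R^{\ell^2+\eps})$, and $\ell^2=\mu-\ell$.

For $\mu=2^\ell$ we repeat the proof of Hua's lemma. Put
$I_j=\int_\T|S|^{2^j}$, so that $I_1\lesssim R$. For $1\le j<\ell$, Weyl
differencing \cite[Lemma~2.3]{Vaughan} gives
\[
 |S(\theta)|^{2^j}\lesssim R^{2^j-j-1}\sum_ma_me(m\theta).
\]
Here $a_m\ge0$ is at most the number of integer tuples $(z_1,\dots,z_j,x)$ of
size $O(R)$ with $\Delta_{z_1}\cdots\Delta_{z_j}G_h(x)=m$, where
$\Delta_zG(x)=G(x+z)-G(x)$. This iterated difference is $O(R^\ell)$. It equals
$z_1\cdots z_j$ times an integer polynomial in $x$ of degree $\ell-j\ge1$.
Thus $a_0\lesssim R^j$, and the divisor bound gives $a_m\lesssim R^\eps$ for
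$m\ne0$. The Fourier coefficients of $|S|^{2^j}$ are nonnegative and have sum
$O(R^{2^j})$. Multiplying by $|S|^{2^j}$ and integrating, we get
\[
 I_{j+1}\lesssim R^{2^j-j-1}\bigl(R^jI_j+R^{2^j+\eps}\bigr).
\]
By induction, $I_\ell\lesssim R^{2^\ell-\ell+\eps}$. This proves
\eqref{eq:mean}.

Now put $\theta=ch\alpha$. By Dirichlet's theorem, there are coprime $a$ and
$r$ with $1\le r\le R^{\ell-1}$ and $|rk\theta-a|\le R^{1-\ell}$. Suppose that
$r>R$. Every translate of $\theta G_h$ has leading coefficient $k\theta$, and
the right side of \eqref{eq:weyl-vinogradov} increases with $N$ because
$J\ge\ell$. So the sum of $e(\theta G_h(n))$ over any interval of length
$O(R)$ is $O(R^{1-1/J+\eps})$, and partial summation gives \eqref{eq:small}.

If $r\le R$, then $L\le R$. Write $\theta=a/(kr)+\beta$. We have
$\gcd(a,kr)\le k$ and
\[
 L\le kr\jp{R^\ell\beta}=\max\{kr,R^\ell|rk\theta-a|\}\le kR.
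\]
Lemma~\ref{lem:poisson} with $G=G_h$ and denominator $kr$ now gives
\eqref{eq:large}.
\end{proof}

\subsection{Verification of the single-scale estimates}
\begin{proposition}\label{prop:diagonal}
If $d>d_k$, then the diagonal form $F$ is admissible.
\end{proposition}
\begin{proof}
We begin with \eqref{eq:A}. Take $R=q$, $\alpha=a/q$ and $p=p_0$. Then
$\nu=k$, and $p'/2>\ell$ by \eqref{eq:dimension}. The reduced denominator of
$cha/q$ is $\gtrsim q/\gcd(q,h)$. Lemma~\ref{lem:poisson} with $\beta=0$ gives
\[
 \Sigma_c(a/q)\lesssim1+\sum_{0<|h|\lesssim q}|\kappa_c(h)|^\ell
 \lesssim1+q^{\eps}\sum_{0<|h|\lesssim q}\frac{\gcd(q,h)}q\lesssim q^{2\eps}.
\]
By \eqref{eq:tensor}, \eqref{eq:A} holds for every $b<k$, and in particular
for $b=5/2$.

For \eqref{eq:B}, apply Lemma~\ref{lem:poisson} in each variable with $j=k$,
$G=c_ix^k$, $r=1$ and $\beta=\tau/R^k$. It shows that the multiplier of
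$T_{R,\tau/R^k}$ is $O(\jp\tau^{-d/k})$. Interpolation with the $\ell^1$ bound
gives the $\ell^{p_-}$ norm $O(\jp\tau^{-2d/(kp_-')})=O(\jp\tau^{-3/2})$.

We turn to \eqref{eq:C}. Put $\delta=(d/2-\mu)/J-1$, which is positive by
\eqref{eq:dimension}. Also by \eqref{eq:dimension}, we can fix $p=p_+>p_0$ so
close to $p_0$ that
\[
 u:=\frac{p'}{2\ell}>1\quad\text{and}\quad k<\nu<k+\min\{\delta,1/4\}.
\]
In particular $p_+<2$. In view of \eqref{eq:tensor}, it suffices to prove, for
each $c$, that
\begin{equation}\label{eq:Sigma}
 \int_{\mathfrak m_R}\Sigma_c(\alpha)^\nu\,d\alpha\lesssim1.
\end{equation}
Let $\eps$ be small. Write $\Sigma_c=|\kappa_c(0)|^{p'/2}+\Sigma'+\Sigma''$,
where $\Sigma'$ contains the terms $h\ne0$ that satisfy \eqref{eq:small}. The
term $h=0$ is bounded. Since $\nu p'/2=d/2$, H\"older's inequality,
\eqref{eq:small} and \eqref{eq:mean} give
\[
 \int_\T(\Sigma')^\nu\,d\alpha
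 \lesssim R^{\nu-1}R^{-(d/2-\mu)/J+C\eps}
 \sum_{0<|h|\lesssim R}\int_\T|\kappa_c(h)|^\mu\,d\alpha
 \lesssim R^{\nu-k-\delta+C\eps}\lesssim1.
\]

Every $h$ in $\Sigma''$ satisfies \eqref{eq:large} for some $r$. Let
$M\in[1,R]$ be a power of two, and consider those $h$ with $M\le L<2M$. The
nonzero integer $l=rkch$ satisfies $|l|\lesssim RM$ and
$R^k\|l\alpha\|\le2RM$. By the divisor bound, each $l$ arises from $O(R^\eps)$
values of $h$. Write $Q=Q_R(\alpha)$. By \eqref{eq:height-count} and $k\ge3$,
the number of these $h$ is $O(R^\eps(RM/Q+M^2/R))$. Since $u>1$,
\[
 \Sigma''\lesssim R^{C\eps}\sum_MM^{-u}\Big(\frac{RM}Q+\frac{M^2}R\Big)
 \lesssim R^{C\eps}\Big(\frac RQ+\frac1R+R^{1-u}\Big)
 \lesssim1+\frac{R^{1+C\eps}}Q.
\]
Finally $\nu>3$, so \eqref{eq:height-integral} gives
\[
 \int_{\mathfrak m_R}(\Sigma'')^\nu\,d\alpha
 \lesssim1+R^{\nu-k-1/4+C\eps}\lesssim1.
\]
This proves \eqref{eq:Sigma}, and hence \eqref{eq:C}.
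\end{proof}

\subsection{Proof of Theorem~\ref{thm:diagonal}}
\begin{proof}
The assertion for $F$ follows from Propositions~\ref{prop:diagonal}
and~\ref{prop:endpoint}. Each solution of $|n_1|^k+\dots+|n_d|^k=\lambda$
satisfies $|n|\le\lambda^{1/k}$ and solves $\pm n_1^k\pm\dots\pm n_d^k=\lambda$
for some choice of signs. Thus $S_\star f$ is at most the sum of the functions
$A_\star|f|$ attached to these $2^d$ diagonal forms, with
$\phi=\one_{[-1,1]^d}$. This gives the weak and strong type bounds for
$S_\star$.

Conversely, $S_\star\one_{\{0\}}(x)\simeq|x|^{k-d}$ for $x\ne0$. This function
does not belong to $\ell^p(\Z^d)$ when $p\le d/(d-k)$.
\end{proof}

\medskip
\noindent{\bf AI Disclosure:} This paper, including its proofs, was written by
an AI system.

\end{document}
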